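# Fundamental groups of locally conformally Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finitely presented group $G$ and every $n\ge 11$ we construct a compact locally conformally Kähler (LCK) $n$-fold with fundamental group $G\times\mathbb Z$. On this manifold only unitary flat bundles carry pluriharmonic metrics. Thus neither the correspondence between flat bundles and Higgs bundles nor the restrictions it places on representations extend to LCK geometry. In the other direction, we prove that the homothety character of every compact non-Kähler LCK manifold lies in the Bieri–Neumann–Strebel invariant. In particular, no nontrivial free product is the fundamental group of a compact LCK manifold.

## 1. Introduction

On a compact Kähler manifold every semisimple flat bundle has a pluriharmonic metric, and so determines a Higgs bundle [Co, S1]. This strongly restricts the fundamental group. By contrast, every finitely presented group is the fundamental group of a compact complex threefold [Ta].

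Lübke [L] studied how much of the Kähler theory survives on Hermitian manifolds. He showed that stable flat bundles always carry Einstein metrics. On surfaces, in degree zero, he showed that these metrics are pluriharmonic, meaning that their pseudocurvature vanishes. Pluriharmonicity is also known for certain special metrics in higher dimension [JY, CW].

We address this problem for LCK manifolds. A connected complex manifold $X$ is **LCK** if its universal cover has a Kähler form $\omega$ such that
$$\gamma^*\omega=e^{\chi(\gamma)}\omega\qquad(\gamma\in\pi_1X)$$
for a homomorphism $\chi:\pi_1X\to\mathbb R$. Up to sign, $\chi$ is the Lee class. The structure is **strict** if $\chi\neq0$. A compact strict LCK manifold of dimension at least 2 has no Kähler metric [Va].

### Previous results

The known restrictions on fundamental groups require extra hypotheses.

* Kokarev and Kotschick [KK] treat complex surfaces and pluricanonical LCK manifolds. They prove the Siu–Beauville theorem for them: a surjection from $\pi_1X$ onto a non-abelian free group forces a holomorphic map onto a curve of genus at least 2. They exclude non-abelian free groups. They also exclude $\Lambda\times\mathbb Z$ when $\Lambda$ is the group of a closed hyperbolic manifold of dimension at least 3. Compact strict pluricanonical manifolds are now known to be Vaisman [MM].
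* Ornea and Verbitsky [OV1] exclude non-abelian free groups for LCK manifolds with potential.
* Kotschick [Ko] shows that groups of non-Kähler Vaisman manifolds have deficiency at most 1.

For general strict LCK manifolds, the only earlier restriction I know is the obvious one, $b_1>0$. The known examples are few. Apart from surfaces and blow-ups, they are essentially the manifolds with potential, certain Oeljeklaus–Toma manifolds, and Kato manifolds; see [OV2, IOP, GO].

### New results

**Theorem A.** *For every finitely presented group $G$ and every $n\ge11$, there is a compact strict LCK manifold $X$ of complex dimension $n$ with*
$$\pi_1X\cong G\times\mathbb Z .$$
*Moreover, every flat bundle on $X$ with a pluriharmonic metric has unitary monodromy, and every holomorphic map from $X$ to a curve of genus at least 2 is constant.*

In particular, the Siu–Beauville theorem is false for LCK manifolds, as is the analogue of Lübke's surface theorem. An irreducible non-unitary representation $G\to SL_r(\mathbb C)$ gives a stable flat bundle of degree zero on $X$. By [L] it has an Einstein metric for every Hermitian metric on $X$, yet none of these defines a Higgs bundle.

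There is nevertheless an obstruction valid for all LCK manifolds. Let $\pi$ be a finitely generated group. A nonzero homomorphism $\chi:\pi\to\mathbb R$ belongs to the **Bieri–Neumann–Strebel invariant** $\Sigma^1(\pi)$ if the vertices with $\chi\ge0$ span a connected subgraph of the Cayley graph [BNS]. Here $\pi$ acts on its Cayley graph on the left.

**Theorem B.** *If $X$ is a compact strict LCK manifold of dimension $n\ge2$, then $\chi\in\Sigma^1(\pi_1X)$.*

**Corollary C.** *The fundamental group of a compact LCK manifold is not a nontrivial free product. If the manifold is not Kähler, the group has deficiency at most 1.*

Indeed, $\Sigma^1$ is empty for nontrivial free products and for groups of deficiency at least 2 [BNS]. Kähler groups are not nontrivial free products [Gr, ABR].

Thus, for a nontrivial finitely presented group $G$, **the group $G\times\mathbb Z$ is always an LCK group, and $G*\mathbb Z$ never is.** I do not claim that the bound 11 is optimal. By [KK] it cannot be lowered to 2.

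### Sources of the methods

The construction combines the telescopic action of Panov and Petrunin [PP] with an infinite toric compactification. Such compactifications were used for Inoue–Hirzebruch surfaces and by Tsuchihashi [Ts] and Sankaran [Sa]. Taking a large homothety factor is an idea of Brunella [Br].

The main difficulty is that blowing up a subvariety on which the Lee class is nonzero destroys the LCK property (see [OV2]). We twist the group action so that all fixed points lie on the toric boundary, where this problem does not arise.

The proof of Theorem B adapts the use of harmonic functions attached to ends [Gr, ABR] to an incomplete Kähler metric. Its last two steps are in the spirit of Simpson's Lefschetz theorem [S2] and of Delzant's work on $\Sigma^1$ of Kähler groups [Del].

## 2. A toric space with a cocompact action

We use standard toric geometry as in [Od].

### 2.1. The group

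Let $\varepsilon=(1+\sqrt5)/2$ and $\mathfrak o=\mathbb Z[\varepsilon]$. On $U=\mathbb R^4$ consider the form
$$q=x_1^2+x_2^2+x_3^2-\varepsilon x_0^2 .$$
Put $\Omega=\{q<0,\ x_0>0\}$ and $|y|=\sqrt{-q(y)}$ for $y\in\Omega$. Hyperbolic space is $\mathbb H^3=\{|y|=1\}$.

For $\{i,j,k\}=\{1,2,3\}$, consider the twelve vectors
$$e_i,\qquad e_0-\varepsilon e_i,\qquad \varepsilon(e_0-e_j-e_k),\qquad \varepsilon^2(e_0-e_i)-\varepsilon(e_j+e_k).$$
They have $q=1$ and mutual products $0,-\varepsilon,-\varepsilon^2$, and they are the face normals of a regular right-angled dodecahedron. Its reflection group $W$ therefore preserves $\mathfrak o^4$. It acts properly and cocompactly on $\mathbb H^3$.

We use the following theorem of Panov and Petrunin [PP].

> For every finitely presented group $G$ there is a finite-index subgroup $\Gamma\subset W$ with $\pi_1(\mathbb H^3/\Gamma)\cong G$.

By [Ar], this means that $\Gamma/\Gamma_{\rm tor}\cong G$, where $\Gamma_{\rm tor}$ is the subgroup generated by the elements of finite order.

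Each point stabilizer in $W$ is conjugate to a group generated by at most three reflections in mutually adjacent faces. So nontrivial torsion elements have order two. Colour the faces with four colours, adjacent faces receiving different colours. Assign to the colours four elements of $\{\pm1\}^3$, any three of which are independent. This defines a homomorphism
$$\nu:W\to\{\pm1\}^3$$
that is injective on every point stabilizer.

Fix $n\ge11$ and set
$$N=\mathfrak o^4\oplus\mathbb Z^{n-8},\qquad M=\operatorname{Hom}(N,\mathbb Z).$$
Let $W$ act trivially on the second summand. The two real embeddings of $\mathfrak o$ give $N_{\mathbb R}=U\oplus F$, with $F=\mathbb R^4\oplus\mathbb R^{n-8}$. The Galois conjugate of $q$ is positive definite. Together with the standard form on $\mathbb R^{n-8}$, it gives a $W$-invariant Euclidean norm on $F$.

Let $A$ act by multiplication by $\varepsilon$ on $\mathfrak o^4$ and trivially on $\mathbb Z^{n-8}$. For $x=(y,u)\in U\oplus F$,
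$$A(y,u)=(\varepsilon y,Au),\qquad \varepsilon^{-1}|u|\le|Au|\le|u|. \tag{1}$$
The group $\Pi=W\times\langle A\rangle$ preserves the connected open cones
$$D=\Omega\times F,\qquad D^\times=\Omega\times(F\setminus\{0\}).$$

### 2.2. The fan

Choose finitely many $m\in M$ that are negative on $\overline\Omega\setminus\{0\}\subset U$ and whose restrictions to $F$ positively span $F^*$. This is possible because rational directions are dense. Let $\mathcal M$ be the union of their $W$-orbits.

For $m\in\mathcal M$ and $y\in\Omega$ we can write
$$p_m(y):=-m(y,0)=\alpha_m|y|\cosh d(y/|y|,o_m).$$
The numbers $\alpha_m>0$ take finitely many values, and the points $o_m$ form a locally finite family in $\mathbb H^3$. The restrictions $m|_F$ have bounded norm.

Put $\varphi_0=\max(0,\sup_{m\in\mathcal M}m)$ on $D$. There are constants $0<c<C$ such that
$$c|u|-C|y|\le\varphi_0(y,u)\le C|u|,\qquad \varphi_0(y,u)=0\ \text{ if }|u|\le c|y|. \tag{2}$$
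For the lower bound, use $W$ to move $y/|y|$ into a fixed compact set, and then use the original finite set of forms. We may also assume that $m(0,u)\le C|u|$ for all $m\in\mathcal M$.

Fix an integer $b\ge2C\varepsilon/c$; in particular $b>\varepsilon$. For $i=(j,m)\in\mathbb Z\times\mathcal M$ put
$$\ell_i=b^j\,m\circ A^j\in M_{\mathbb Q},\qquad \varphi=\max(0,\sup_i\ell_i)\quad\text{on }D.$$

On a compact subset of $D$, only finitely many $\ell_i$ exceed any given positive number. Indeed, (1) and (2) give $\ell_i\le0$ for $j\gg0$ and $\ell_i\le C(b/\varepsilon)^j|u|$ for $j<0$. For fixed $j$, we have $\ell_i\to-\infty$ uniformly as $m$ leaves finite sets.

The lower bound in (2), applied to $A^jx$ with $j\ll0$, shows that $\varphi>0$ on $D^\times$. So $\varphi$ is convex on $D$ and is locally a finite maximum of the $\ell_i$ on $D^\times$. It is $W$-invariant and satisfies $\varphi\circ A=b^{-1}\varphi$.

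Define convex cones
$$\sigma_i=\{x\in D:\ell_i(x)=\varphi(x)\}\cup\{0\},$$
and let $I$ be the set of indices with $\dim\sigma_i=n$.

**Lemma 1.** *The cones $\sigma_i$, $i\in I$, and their faces form a $\Pi$-invariant rational polyhedral fan $\Sigma$. Its support is $D^\times\cup\{0\}$, and it is locally finite in $D^\times$.*

*Proof.* We first show that $\sigma_i\cap\{|y|=1\}$ is a compact subset of $D^\times$. We may take $i=(0,m)$. If $0\ne x=(y,u)\in\sigma_i$, then $m(x)\ge0$, so $p_m(y)\le C|u|$. Also
$$C|u|\ge m(x)\ge b\,\varphi_0(Ax)\ge 2C|u|-bC\varepsilon|y|.$$
Hence $p_m(y)\le C|u|\le bC\varepsilon|y|$, which gives the compactness.

Near this compact set, $\varphi$ is the maximum of finitely many $\ell_k$. By convexity, a nonzero $\sigma_i$ is therefore cut out in $N_{\mathbb R}$ by $\ell_i\ge0$ and finitely many inequalities $\ell_i\ge\ell_k$. So it is a pointed rational polyhedral cone. The intersection $\sigma_i\cap\sigma_k$ is its face $\{\ell_i=\ell_k\}$. The $\sigma_i$ form a locally finite closed cover of $D^\times$, so those of dimension $n$ already cover it. ∎

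### 2.3. The action

Let $T=N\otimes\mathbb C^*$. Define $\operatorname{Log}:T\to N_{\mathbb R}$ by $|z^m|=e^{-m(\operatorname{Log}z)}$. Let $T_\Sigma$ be the normal toric space of $\Sigma$, and put
$$B=T_\Sigma\setminus T,\qquad Y^\circ=\operatorname{Log}^{-1}(D),\qquad Y=Y^\circ\cup B.$$

The star of each ray of $\Sigma$ is finite and complete, because $D^\times$ is open and the fan is locally finite there. Hence **the irreducible components of $B$ are compact**. Since $D^\times$ is connected, **$B$ is connected**.

We will use the following fact.

$(*)$ If $z_k\in T$ converges to a point in the orbit of a nonzero cone $\tau$, then $\operatorname{Log}z_k$ tends to infinity and stays within bounded distance of $\tau$.

To see this, note that finitely many generators of $\tau^\vee\cap M$ are bounded below on the sequence $\operatorname{Log}z_k$. The polyhedron defined by these bounds is the sum of $\tau$ and a compact set. The sequence tends to infinity because $\operatorname{Log}$ is proper.

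By $(*)$, $Y$ is open in $T_\Sigma$.

Regard $\{\pm1\}^3$ as a subgroup of the factor $(\mathbb C^*)^{n-8}$ of $T$. Let $A$ act on $T_\Sigma$ by its toric automorphism, and let $W$ act by the **twisted action**
$$\gamma\cdot z=\nu(\gamma)\,\gamma_*(z). \tag{3}$$
This defines an action of $\Pi$, because its linear action fixes $(\mathbb C^*)^{n-8}$ pointwise. The action preserves $Y$, and $\operatorname{Log}$ is equivariant.

**Lemma 2.** *The action of $\Pi$ on $Y$ is properly discontinuous and cocompact. It is free on $Y^\circ$.*

*Proof.* The function $t(y,u)=|y|/(1+|u|)$ is $W$-invariant and satisfies $\varepsilon t\le t\circ A\le\varepsilon^2t$. Fix $o\in\mathbb H^3$ and put
$$K_R=\{(y,u)\in D:\ d(y/|y|,o)\le R,\ \ R^{-1}\le t(y,u)\le R\}.$$
Only finitely many $g\in\Pi$ satisfy $gK_R\cap K_R\neq\emptyset$, and $\Pi K_R=D$ for large $R$.

By $(*)$, each point of $Y$ has a neighbourhood whose torus part lies in some $\operatorname{Log}^{-1}(K_R)$. The torus is dense, so the action is properly discontinuous.

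The set $K_R$ is closed in $N_{\mathbb R}$. Its part with $|u|\le1$ is compact. Its part with $|u|\ge1$ lies in the cone over a compact subset of $D^\times$, hence in finitely many $\sigma_i$. Each $\operatorname{Log}^{-1}(\sigma_i)$ is relatively compact in $T_\Sigma$. Thus $\operatorname{Log}^{-1}(K_R)$ has compact closure, and this closure lies in $Y$. For large $R$, its translates form a locally finite closed family covering $Y^\circ$, so they cover $Y$.

Finally, suppose that $\gamma A^j$ fixes a point of $Y^\circ$. Comparing $|y|$ gives $j=0$, so $\gamma$ fixes a point of $\mathbb H^3$. Projecting (3) to $(\mathbb C^*)^{n-8}$ gives $\nu(\gamma)=1$. Hence $\gamma=1$. ∎

### 2.4. Kähler potentials

A *continuous Kähler structure* on a reduced complex space is a system of continuous strictly plurisubharmonic (psh) local potentials whose differences are locally real parts of holomorphic functions. It is *smooth* if the potentials are restrictions of smooth strictly psh functions under local embeddings.

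**Lemma 3.** *The space $Y$ has a $W$-invariant continuous Kähler structure $\omega$ with $A^*\omega=b^{-1}\omega$.*

*Proof.* For $(0,m)\in I$, let $S_m$ be the minimal generating set of the semigroup $\sigma_{(0,m)}^\vee\cap M$. Modulo $W$ there are finitely many pairs $(m,s)$ with $s\in S_m$. We can choose $\delta>0$ so that, for all of them,
$$-2\delta s\le\tfrac12(\varphi-m)\ \text{ on }D,\qquad -2\delta s(y,0)\le\tfrac12p_m(y)\ \text{ on }\Omega .$$
For the first inequality, Farkas' lemma writes $s$ as a nonnegative combination of $m$ and finitely many forms $m-\ell_k$. Each of these is at least $m-\varphi$ on $D$. The second inequality holds for small $\delta$ because $p_m>0$ on $\overline\Omega\setminus\{0\}$.

Define
$$\Phi_{(0,m)}=m+\delta\log\Big(1+\sum_{s\in S_m}e^{-2s}\Big),\qquad \Phi_{(j,m)}=b^j\,\Phi_{(0,m)}\circ A^j,\qquad \Phi=\sup_{i\in I}\Phi_i .$$
Then $\Phi$ is $W$-invariant and $\Phi\circ A=b^{-1}\Phi$. By the choice of $\delta$, there is a constant $C'$ such that, on $D$,
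$$\ell_i\le\Phi_i\le\tfrac12(\ell_i+\varphi)+C'b^j\qquad(i=(j,m)), \tag{4}$$
$$\Phi_{(0,m)}(y,u)\le C'(1+|u|)-\tfrac12p_m(y). \tag{5}$$
By (5), for each $R$ there is $j_R$ such that $\Phi_{(j,m)}<0$ on $K_R$ whenever $j>j_R$.

*Interior points.* We have $\Phi>0$ on $D$. On $D^\times$ this follows from $\Phi\ge\varphi$. If $u=0$, it follows from $\Phi_{(0,m)}(0)>0$, since $A^jx\to0$ as $j\to-\infty$.

On a compact subset of $D$, the terms with $j\gg0$ are negative. By (5), the positive parts of the terms tend uniformly to zero as $j\to-\infty$. For fixed $j$, all but finitely many terms are negative. So $\Phi$ is locally a finite maximum.

The characters in $S_m$ embed the affine toric chart of $\sigma_{(0,m)}$, so each $\Phi_i\circ\operatorname{Log}$ is strictly psh. Thus $\Phi\circ\operatorname{Log}$ is continuous and strictly psh on $Y^\circ$.

*Boundary points.* Let $z$ lie in the orbit of a nonzero cone $\tau$. Choose $i_0\in I$ with $\tau\subset\sigma_{i_0}$, and put $\ell=\ell_{i_0}$. We show that $(\Phi-\ell)\circ\operatorname{Log}$ extends to a continuous strictly psh function near $z$.

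Consider first the finitely many $i\in I$ with $\tau\subset\sigma_i$. The form $\ell_i-\ell$ vanishes on $\tau$. So near $z$ the function $(\ell_i-\ell)\circ\operatorname{Log}$ is a multiple of $\log|f|$ for a holomorphic unit $f$. Hence $(\Phi_i-\ell)\circ\operatorname{Log}$ extends to a smooth strictly psh function near $z$.

It remains to show that the other indices do not contribute near $z$. Take a closed conical neighbourhood of $\tau\setminus\{0\}$ with compact base in $D^\times$. On it, $\varphi$ is a finite maximum, and $\ell_i\le\varphi/2$ for all but finitely many $i$. By $(*)$, as torus points approach $z$, their logarithms lie in this neighbourhood and in some fixed $K_R$. Moreover $\varphi\to+\infty$, while $\varphi-\ell$ stays bounded.

If $\tau\not\subset\sigma_i$, then $\ell-\ell_i$ is nonnegative and not identically zero on $\tau$. A positive multiple of it is a character vanishing at $z$, so $\ell_i-\ell\to-\infty$. The bound $\ell_i\le\varphi/2$ makes this convergence uniform over all such $i$. By (4), $\Phi_i-\ell\to-\infty$ uniformly over those with $j\le j_R$. Those with $j>j_R$ have $\Phi_i<0<\Phi$. This proves the claim.

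On overlaps, these potentials differ locally by multiples of $\log|f|$ with $f$ a unit. The transformation rules for $\omega$ follow from those for $\Phi$ and $\varphi$. ∎

## 3. Proof of Theorem A

Choose $\Gamma\subset W$ of finite index with $\Gamma/\Gamma_{\rm tor}\cong G$. Put
$$Y_0=Y/\Gamma,\qquad X_0=Y_0/\langle A\rangle,\qquad X^\circ=Y^\circ/(\Gamma\times\langle A\rangle).$$
By Lemma 2, $X_0$ is a compact normal complex space and $X^\circ$ is smooth. Point stabilizers in $\Gamma\times\langle A\rangle$ are finite, so they lie in $\Gamma_{\rm tor}$. In particular $Y_0\to X_0$ is an unramified infinite cyclic cover.

By Hironaka's theorem (see [BM]), there is a resolution $X\to X_0$ that is a finite sequence of blow-ups along smooth connected centres lying over $X_0\setminus X^\circ$. We show that $X$ has the stated properties.

### 3.1. The LCK metric

**Descent.** Average the local potentials of Lemma 3 over the finite stabilizers. The averages descend to continuous psh functions on $Y_0$. They are strictly psh, because smooth functions on $Y_0$ pull back to smooth functions on $Y$. Their differences are real parts of holomorphic functions, again by averaging. So $Y_0$ has a continuous Kähler structure with $A^*\omega=b^{-1}\omega$.

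**Smoothing.** Richberg's theorem [Ri] says that a continuous strictly psh function on a complex space can be uniformly approximated by smooth strictly psh functions. We patch such approximations as in [Var], keeping track of the factor $b$.

Choose finitely many open sets $V_\alpha\Subset U_\alpha\Subset Y_0$ such that the $A$-translates of the $V_\alpha$ cover $Y_0$, with a potential $\psi_\alpha$ defined near $\overline U_\alpha$. Let $\beta_\alpha$ be smooth, equal to $1$ on $V_\alpha$, and equal to $-1$ outside a compact subset of $U_\alpha$.

For small $\eta>0$, the function $\psi_\alpha+\eta\beta_\alpha$ is strictly psh. So there is a continuous $h_\alpha$ on $U_\alpha$ such that $\psi_\alpha+h_\alpha$ is smooth and strictly psh, and
$$|h_\alpha-\eta\beta_\alpha|<\eta/3 .$$

At each point of $Y_0$, let $h$ be the regularized maximum [Dem, I.5.18] of those functions $b^jh_\alpha\circ A^j$ that are defined there, with respective widths $b^j\eta/3$. Near the boundary of its domain, each such function plus its width is negative. At every point, some such function minus its width is positive. So functions near the boundary of their domain do not contribute, and $h$ is continuous. It satisfies $h\circ A=b^{-1}h$.

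For any local potential $\psi$, the sum $\psi+h$ is a regularized maximum of smooth strictly psh functions. We obtain a smooth Kähler structure on $Y_0$, still satisfying $A^*\omega=b^{-1}\omega$.

**Blowing up.** Suppose that the cyclic cover at some stage of the resolution has a smooth Kähler structure with $A^*\omega=b^{-1}\omega$. Let $Z$ be a connected component of the preimage of the next centre. It is smooth, hence irreducible. So its image in $Y_0$ lies in one irreducible component of $B/\Gamma$. That component is compact and the map to $Y_0$ is proper. Therefore **$Z$ is compact**.

The preimage of the centre is thus the disjoint union of the $A^jZ$. Choose a relatively compact neighbourhood of $Z$ whose translates are disjoint, and let $\mu$ be the blow-up of the cover.

The tautological line bundle associated with $Z$ is relatively ample over this neighbourhood and trivial away from the preimage of $Z$. It has a curvature form $\Theta$, compactly supported over the neighbourhood, such that $\mu^*\omega+\eta\Theta$ is Kähler there for small $\eta>0$. This is the usual construction of a Kähler form on a blow-up; see [Var]. Then
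$$\mu^*\omega+\eta\sum_{j\in\mathbb Z}b^j(A^j)^*\Theta$$
is Kähler, and $A^*$ multiplies it by $b^{-1}$. By induction, $X$ is strict LCK.

### 3.2. The fundamental group

Since $Y^\circ\cong(S^1)^n\times D$ and $D$ is convex, there is an exact sequence
$$1\to N\to\pi_1X^\circ\to\Gamma\times\mathbb Z\to1 .$$
The map $\pi_1X^\circ\to\pi_1X$ is surjective, because $X\setminus X^\circ$ is a proper analytic subset of a manifold. Let $K$ be its kernel. Let $K'$ be the kernel of the natural surjection $\pi_1X^\circ\to G\times\mathbb Z$.

The group $G\times\mathbb Z$ acts freely and properly on $Y/\Gamma_{\rm tor}$, with quotient $X_0$. This covering pulls back to $X$, so $K\subset K'$.

For the converse, note that a holomorphic disc in $X_0$ whose punctured disc lies in $X^\circ$ lifts to $X$. Its boundary loop therefore lies in $K$.

For $v\in N\cap D^\times$, the one-parameter subgroup $\zeta\mapsto\zeta^v$ maps $0<|\zeta|<1$ into $Y^\circ$. It extends over $\zeta=0$ in $Y$, because $v$ lies in the support of $\Sigma$. Hence $v\in K$. The lattice points of an open cone generate the lattice, so $N\subset K$.

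Now let $\gamma\in\Gamma$ have order two. Choose $v'\in\mathbb Z^{n-8}$ with $(-1)^{v'}=\nu(\gamma)$; note that $v'\ne0$. Put
$$v=\big(2(e_0+\gamma e_0),\,v'\big)\in N\cap D^\times .$$
Then $\gamma v=v$, and (3) gives
$$\gamma\cdot\zeta^v=\nu(\gamma)\zeta^v=(-\zeta)^v .$$
So the image of $\zeta^v$ in $X_0$ is a holomorphic function of $\zeta^2$. The boundary loop of the resulting disc lies in $K$ and maps to a conjugate of $\gamma$ in $\Gamma$.

These loops and $N$ normally generate $K'$. Hence $K=K'$, and $\pi_1X\cong G\times\mathbb Z$.

### 3.3. Flat bundles and maps to curves

The universal cover $\widetilde X$ is a proper modification of the normal space $Y/\Gamma_{\rm tor}$, so the fibres of this modification are connected. Let $\widetilde B\subset\widetilde X$ be the preimage of $B/\Gamma_{\rm tor}$. It is connected and $\pi_1X$-invariant, and its irreducible components are compact. By the maximum principle, every smooth psh function on $\widetilde X$ is constant on $\widetilde B$.

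Let $h$ be a pluriharmonic metric on a flat bundle over $X$. For each flat section $s$ on $\widetilde X$, the function $|s|_h^2$ is psh. This is the local computation in the vanishing theorem of [L, §3], applied to every Hermitian metric on the base. So $h$ induces the same Hermitian form on the space of flat sections at all points of $\widetilde B$. This form is invariant under the monodromy, which is therefore unitary.

Likewise, a holomorphic map from $X$ to a curve of genus at least 2 lifts to an equivariant map from $\widetilde X$ to the unit disc. The lift is constant on $\widetilde B$. The surface group acts freely on the disc, so the image of $\pi_1X$ in it is trivial. The lift therefore descends to the compact manifold $X$ and is constant. ∎

## 4. Proof of Theorem B

Write $\pi=\pi_1X$, and let $\omega$ be the Kähler form on $\widetilde X$. We normalize $d^c$ so that $du\wedge d^cu\ge0$ for real $u$.

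The conformal class on $X$ contains a Gauduchon metric [Ga]. Write its lift as $H^{1/(n-1)}\omega$. Then $H>0$ and
$$dd^cH\wedge\omega^{n-1}=0,\qquad H\circ\gamma=e^{-(n-1)\chi(\gamma)}H .$$
In particular, $H$ is harmonic for $\omega$.

Say that a form $\alpha$ on $\widetilde X$ has **weight $s$** if $H^{-s}\alpha$ is $\pi$-invariant. Weights add under wedge products and are preserved by $d$ and $d^c$. The form $\omega$ has weight $-1/(n-1)$. Forms of weight zero descend to $X$, where Stokes' theorem applies.

**Proposition 4.** *For some $a>0$, the set $\{H<a/3\}$ lies in a single connected component of $\{H<a\}$.*

This implies Theorem B. Map a Cayley graph of $\pi$ equivariantly to $\widetilde X$. Since $X$ is compact, paths in $\widetilde X$ are uniformly shadowed by edge paths. So there are constants $c$ and $L$ such that any two vertices with $\chi\ge c$ are joined within $\{\chi\ge c-L\}$. After a left translation we may assume $c\ge L$. Any vertex with $\chi\ge0$ is joined within $\{\chi\geq 0\}$ to one with $\chi\ge c$, by repeated right multiplication by a generator on which $\chi>0$. Hence $\{\chi\ge0\}$ is connected.

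We now prove Proposition 4. **Assume that it fails for every $a$.**

### Step 0. Harmonic functions attached to components

Let $C$ be a component of $\{H<a\}$. Put $v_C=1-H/a$ on $C$ and $v_C=0$ elsewhere. This function is continuous and subharmonic.

Let $u_C$ be its least harmonic majorant. It is the increasing limit, along an exhaustion of $\widetilde X$, of the harmonic functions with boundary values $v_C$. The inequality $\sum_Cv_C\le1$ therefore gives $\sum_Cu_C\le1$. At a point of a component $C_0$ we obtain
$$1-u_{C_0}\le H/a,\qquad \sum_{C\ne C_0}u_C\le H/a. \tag{6}$$
Consequently
$$e_a:=\sum_Cu_C(1-u_C)\le\min(1,2H/a)\quad\text{on }\widetilde X. \tag{7}$$

By our assumption and (6), for each $a$ there is a component $C$ with the following property.

$(**)$ On $\{H<a/3\}$, the function $u_C$ omits the interval $[1/3,2/3]$ and takes values on both sides of it.

In particular $e_a>0$ everywhere.

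Fix $x_0\in\widetilde X$. Apply Harnack's inequality and interior estimates to whichever of $u_C$ and $1-u_C$ is smaller at $x_0$. For each compact set $K$ and each $k$, this gives
$$\|du_C\|_{C^k(K)}+\|u_C(1-u_C)\|_{C^k(K)}\le L_{K,k}\,u_C(x_0)\big(1-u_C(x_0)\big), \tag{8}$$
with $L_{K,k}$ independent of $a$ and $C$.

For $0<s<1$ define
$$P_s=\int_0^\infty e_a\,a^{s-1}\,da,\qquad \eta_s=\int_0^\infty\sum_C du_C\wedge d^cu_C\;a^{s-1}\,da .$$
The integrands are measurable in $a$. Indeed, label each component by the first point of a fixed dense sequence that it contains, and note that the function $u_C$ of the component containing a given point increases with $a$.

By (7) and (8), the sums and integrals converge locally with all derivatives. Deck transformations permute the components and rescale $a$, so $P_s>0$ and $\eta_s\ge0$ both have weight $s$. From (7) and the harmonicity of $u_C$,
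$$P_s\le\frac{(2H)^s}{s(1-s)},\qquad dd^cP_s\wedge\omega^{n-1}=-2\,\eta_s\wedge\omega^{n-1}. \tag{9}$$

### Step 1. For almost every $a$, all $u_C$ are pluriharmonic

If $u$ is harmonic, then $dd^cu$ is a primitive real $(1,1)$-form. The Hodge–Riemann relation gives
$$dd^c(du\wedge d^cu)\wedge\omega^{n-2}=-(dd^cu)^2\wedge\omega^{n-2}=c_n|dd^cu|^2\omega^n,\qquad c_n>0. \tag{10}$$

If $n\ge3$, take $s=(n-2)/(n-1)$. Then $d^c\eta_s\wedge\omega^{n-2}$ has weight zero, so
$$\int_Xdd^c\eta_s\wedge\omega^{n-2}=0 .$$
The claim follows from (10).

If $n=2$, we let $s\to0$. By (9) and integration by parts,
$$2\int_XH^{1-s}\eta_s\wedge\omega=-\int_XP_s\,dd^c(H^{1-s})\wedge\omega=s(1-s)\int_XP_sH^{-1-s}\,dH\wedge d^cH\wedge\omega .$$
By (9) again, this is bounded independently of $s$. Compactness of $X$ gives $dd^c(H^{-s})\le LsH^{1-s}\omega$ for a constant $L$. Hence
$$0\le\int_XH^{-s}dd^c\eta_s=\int_Xdd^c(H^{-s})\wedge\eta_s=O(s).$$
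The claim follows from (10) and Fatou's lemma, applied on each translate of a fundamental domain.

### Step 2. The function $H$ is pluriharmonic

Step 1 gives $dd^cP_s=-2\eta_s\le0$. By (8), the functions $P_s/P_s(x_0)$ are locally bounded with all derivatives. Along a sequence $s\to1$ they converge to a function $P\ge0$ of weight 1, with $P(x_0)=1$ and $dd^cP\le0$.

The form $d^cP\wedge\omega^{n-1}$ has weight zero, so Stokes' theorem forces $dd^cP=0$. Let $\lambda$ be the minimum of $P/H$ on $X$. The harmonic function $P-\lambda H$ is nonnegative and has a zero, so it vanishes identically. Thus $\lambda>0$ and $dd^cH=0$.

### Step 3. For almost every $a$, all $u_C$ satisfy $\partial u_C\wedge\partial H=0$

By Step 2, the form $H^r\,dH\wedge d^cH$ is closed for every real $r$. Choose $r$ so that
$$d^cP_{1/2}\wedge H^r\,dH\wedge d^cH\wedge\omega^{n-2}$$
has weight zero. Stokes' theorem gives
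$$\int_XH^r\,\eta_{1/2}\wedge dH\wedge d^cH\wedge\omega^{n-2}=0 .$$
Each $u_C$ contributes a positive multiple of $|\partial u_C\wedge\partial H|^2$ to the integrand. This proves the claim.

Fix a value of $a$ for which Steps 1 and 3 hold, and a component $C$ satisfying $(**)$. Since $\widetilde X$ is simply connected, there are holomorphic functions $f$ and $w$ with
$$\operatorname{Re}f=u_C,\qquad \operatorname{Im}w=H,\qquad df\wedge dw=0 .$$
The nonconstant map $w$ takes values in the upper half-plane $\mathfrak h$. It is equivariant for an action of $\pi$ by hyperbolic isometries:
$$w\circ\gamma=e^{-(n-1)\chi(\gamma)}w+\beta_\gamma,\qquad\beta_\gamma\in\mathbb R .$$
An affine map of this form that fixes a point of $\mathfrak h$ is the identity.

### Step 4. Every connected component of a fibre of $w$ contains a regular point

Suppose that a component $\widetilde E$ of $w^{-1}(w_0)$ consists of critical points. The function $w$ is locally constant on its critical set, so $\widetilde E$ is a connected component of that $\pi$-invariant analytic set. Its image $E\subset X$ is therefore a compact hypersurface.

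The stabilizer of $\widetilde E$ fixes $w_0$, so it preserves $w$. Thus $w-w_0$ descends to a neighbourhood $O$ of $E$. After shrinking $O$, its zero set is exactly $E$.

The functions $(w-w_0)^{-k}$, $k\ge1$, are Čech cocycles for the cover $\{O,X\setminus E\}$. Since $H^1(X,\mathcal O_X)$ is finite-dimensional, a nontrivial linear combination of them is a coboundary. This gives a meromorphic function on $X$ that is holomorphic off $E$ and tends to infinity along $E$. It is a nonconstant holomorphic map $p:X\to\mathbb P^1$.

The level sets of $w$ near $E$ are compact, so $p$ is locally constant on them. Hence $dp\wedge dw=0$ on an open set, and therefore on all of $\widetilde X$.

Let $\widetilde X'\subset\widetilde X$ be the preimage of the regular values of $p$. It is $\pi$-invariant, and it is connected because its complement is a proper analytic subset. For $x\in\widetilde X'$, the function $H$ is constant on the component through $x$ of the fibre of $p$ in $\widetilde X$. So the stabilizer of this component preserves $\omega$, and $\omega$ descends to its compact image $Z_x\subset X$. Put
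$$V(x)=\int_{Z_x}\omega^{n-1}>0 .$$
By the theorems of Ehresmann and Stokes, $V$ is locally constant, hence constant. But $V(\gamma x)=e^{(n-1)\chi(\gamma)}V(x)$. This contradicts $\chi\neq0$.

### Step 5. The contradiction

Call a pair $(O,\Delta)$ *good* if $\Delta\subset\mathfrak h$ is an open disc, $O$ is a connected component of $w^{-1}(\Delta)$, and $w:O\to\Delta$ has a holomorphic section $\sigma$.

For a good pair, $df\wedge dw=0$ gives $f=(f\circ\sigma)\circ w$ near the section. By the identity theorem, this holds on all of $O$.

By Step 4, every point of $\widetilde X$ lies in $O$ for some good pair. The group $\pi$ permutes the good pairs, acts cocompactly on $\widetilde X$, and acts isometrically on $\mathfrak h$. So there is $\rho>0$ such that every $x$ lies in $O$ for a good pair whose disc contains the hyperbolic disc of radius $\rho$ about $w(x)$.

Thus each $x$ determines a germ $\hat f_x$ at $w(x)$ with $f=\hat f_x\circ w$ near $x$. This germ extends to the disc of radius $\rho$. At every point of that disc, the germ of the extension is again of the form $\hat f_{x'}$.

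It follows that $w$ is surjective and that these germs continue along every path in $\mathfrak h$. By the monodromy theorem and the identity theorem, $f=\hat f\circ w$ for a holomorphic function $\hat f$ on $\mathfrak h$.

By $(**)$, on the connected strip $\{0<\operatorname{Im}w<a/3\}$ the continuous function $\operatorname{Re}\hat f$ omits $[1/3,2/3]$ and takes values on both sides of it. This is impossible. Proposition 4 and Theorem B follow. ∎
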